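\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}\newcommand{\HH}{\mathbf H}\newcommand{\OO}{\mathcal O}
\newcommand{\Qb}{\overline{\mathbf Q}}\newcommand{\Eb}{\overline{\mathcal E}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\alg}{\mathrm{alg}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\mm}{\mathfrak m}\newcommand{\qq}{\mathfrak q}\newcommand{\cc}{\mathfrak c}
\newcommand{\lf}{\mathfrak l}\newcommand{\ff}{\mathfrak f}\newcommand{\NN}{\mathfrak N}
\newcommand{\bS}{\mathbf S}\newcommand{\one}{\mathbf 1}
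\newcommand{\rsum}{\sideset{}{^*}\sum}

\begin{document}
\title{Denominators of Eisenstein classes for $\GL_2$ over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a Hecke character of type $(m+2,-n)$ of an imaginary quadratic field, with $m\ge n\ge0$. Harder conjectured that the denominator of the associated Eisenstein class in the first cohomology of a Bianchi group is given by the algebraic part of $L(0,\chi)$. We prove this at every prime $p>\max(3,m+1)$ that is prime to the discriminant and the conductor, provided $\chi$ is not congruent to the trivial character. This proviso is automatic if $m=n$ or $p>m+3$. The class number is arbitrary, and $p$ and the primes of the conductor may be split or not.
\end{abstract}
\maketitle

\section{Introduction: elliptic Dedekind sums and denominators}

\subsection{Sczech's homomorphism}
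Let $K\subset\C$ be an imaginary quadratic field with ring of integers $\OO$, and let $\Lambda=\Omega\OO$ be a lattice with multiplication by $\OO$. Write $E_k(z)$ for the value at $s=0$ of $\sum'_{\lambda\in\Lambda}(z+\lambda)^{-k}|z+\lambda|^{-s}$. Sczech \cite{Sc} discovered that
\[
\Phi\begin{pmatrix}a&b\\c&d\end{pmatrix}=2iE_2(0)\,\mathrm{Im}\,\frac{a+d}{c}-\frac1c\sum_{r\in\Lambda/c\Lambda}E_1\Big(\frac{ar}{c}\Big)E_1\Big(\frac rc\Big)\qquad(c\ne0)
\]
extends to a homomorphism $\SL_2(\OO)\to\C$. For a suitable $\Omega$, the values of $2\Phi$ are algebraic integers. On the unipotent matrix with upper right entry $b$, the value of $\Phi$ is $(b-\bar b)E_2(0)$. The class normalised by its behaviour at infinity is therefore $\Phi/E_2(0)$, and the $L$-value $E_2(0)$ bounds its denominator.

\medskip\noindent{\it Example.} For $K=\Q(\sqrt{-67})$ one has $E_2(0)=2\cdot19$, see \cite{Br}. The prime $19$ occurs in the denominator unless it divides all the elliptic Dedekind sums above. Sczech's formula alone does not exclude this.

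\subsection{A conjecture and a theorem}
Harder \cite{Ha} attached an Eisenstein class $\Eis$ to each Hecke character $\chi$ of $K$ of type $(m+2,-n)$, where $m\ge n\ge0$. It has coefficients in $\mathrm{Sym}^m\otimes\overline{\mathrm{Sym}}{}^n$. He proved that it is rational, and conjectured that its denominator is given by $L(0,\chi)$; see \cite{Be1,Br}. Let $-D$ be the discriminant of $K$ and put
\[
L^\alg(0,\chi)=(m+1)!\,\Big(\frac{2\pi}{\sqrt D}\Big)^{n}\,\frac{L(0,\chi)}{\Omega^{m+n+2}} .
\]

\medskip\noindent{\bf Theorem.} {\it Let $p>\max(3,m+1)$ be prime to $D$ and to the conductor of $\chi$. Fix a place above $p$ at which $\chi$ is not congruent to the trivial character. At this place, the denominator of $\Eis$ is exactly the numerator of $L^\alg(0,\chi)$.}

\medskip
The precise statement is Theorem \ref{A}. We do not treat the primes $p\le\max(3,m+1)$, nor those dividing the discriminant or the conductor.

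\subsection{Relation with the work of Berger and Branchereau}
Over $\Q$ the conjecture is known; see Bekki and Sakamoto \cite{BS}, and Stevens \cite{St} for weight two.

Over $K$, Berger \cite{Be1} proved in many cases that the $L$-value divides the denominator. He assumes that $p$ is split, unless $m=n=0$, and imposes conditions on the conductor. These restrictions come from the theorems of Hida and Finis on anticyclotomic twists. His method gives no upper bound. He allows the prime $p=m+1$, which we exclude.

Branchereau \cite{Br} deduced an upper bound from Sczech's formula, for trivial coefficients and level one. His bound is a product of $L$-values over the characters of the class group. Combined with Berger's theorem, it gives the exact denominator, in that weight and level, for the seven fields of class number one with $\OO^\times=\{\pm1\}$. The case of $\Q(i)$ and unramified $\chi$ goes back to K\"onig, as explained in \cite{Be1}. Integral Eisenstein classes have also been constructed by Bergeron, Charollois and Garc\'{\i}a \cite{BCG2}, by Kings and Sprang \cite{KS}, and by Du \cite{Du}. Such constructions bear on the upper bound only.

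\subsection{The method}
We smooth the Eisenstein series so that it decays at certain cusps, and evaluate it on modular symbols. We take this technique from \cite[Chapters 7 and 9]{BCG1} and \cite{BCG2}. In general the periods involve non-holomorphic Eisenstein--Kronecker numbers. We observe that one particular period involves only values of classical elliptic functions, and that the cocycle relation recovers all the others from it. This gives the upper bound, for inert as well as split $p$.

For the lower bound we twist by characters, as Stevens and Berger do. We use the $\Z_q$-extension ramified at a single split prime $\qq$ in place of the anticyclotomic one. The required non-vanishing modulo $p$ is an analogue of Washington's theorem. We prove it by Sinnott's method \cite{Si}, which Gillard \cite{Gi} and Lamplugh \cite{La} adapted to CM elliptic curves; see also \cite{KL,Ta}. We give a full proof because we need supersingular reduction and arbitrary class number.

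\section{Statement of the main results}

\subsection{Notation}
Put $w=\#\OO^\times$ and $\kappa=2\pi/\sqrt D$, and let $h_K$ be the class number. Fix $m\ge n\ge0$ and a prime $p>\max(3,m+1)$ with $p\nmid D$. Let $R\subset\Qb\subset\C$ be a valuation ring above $p$, with maximal ideal $\mm$. Choose $\Omega$ so that the Weierstrass equation of $\mathcal E=\C/\Omega\OO$ has coefficients in $R$ and good reduction $\Eb$.

Let $\A$ be the ring of finite ad\`eles of $K$. Let $\|\cdot\|$ be the id\`ele norm, so that $\|\lambda\|=|\lambda|^{-2}$ for $\lambda\in K^\times$. A \emph{Hecke character of type $(a,b)$} is a character $\nu:\A^\times\to\Qb^\times$ with open kernel such that $\nu(\lambda)=\lambda^{-a}\bar\lambda^{-b}$ on $K^\times$. It takes values in $R^\times$ on id\`eles that are units at $p$. If $\nu$ is unramified at $\lf$, then $\nu(\lf)$ denotes its value on a uniformiser.

Throughout, $\chi$ has type $(m+2,-n)$ and conductor $\ff$ prime to $p$. We put $\chi'=\chi\|\cdot\|^{-1}$. We write $\chi\equiv1$ if $\chi(\lf)\equiv1\pmod\mm$ for all $\lf\nmid p\ff$. The number $L^\alg(0,\chi)$ is algebraic by Damerell's theorem. It is non-zero, because $L(0,\chi)$ is the value at $1+(m-n)/2\ge1$ of the $L$-function of a unitary character that is not a power of the norm.

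Let $\mathcal S$ be the module of locally constant, compactly supported functions $\varphi:\A^2\to R$ that are spherical above $p$. Here \emph{spherical at $\lf$} means of the form $\varphi^\lf\otimes\one_{\OO_\lf^2}$. Let $G^p$ be the group of elements of $\GL_2(\A)$ that are trivial at $p$, and let $G_{(p)}=\GL_2(\OO\otimes\Z_{(p)})$. Both act on $\mathcal S$ by $g\varphi=\varphi\circ g^{-1}$. Let $\mathcal S_\chi\subset\mathcal S$ be defined by $\varphi(uv)=\chi(u)^{-1}\varphi(v)$ for $u\in\widehat\OO^\times$.

Let $\psi$ be the character of $\A$ that restricts to $e^{\kappa(\lambda-\bar\lambda)}$ on $K$. The lattice $\widehat\OO$ is self-dual, and we give it volume $1$. Put
\[
\hat\phi(\alpha)=\int_\A\phi(x)\psi(-\alpha x)\,dx,\qquad
\tilde\varphi(\alpha,\beta)=\int_\A\varphi(x,\beta)\psi(-\alpha x)\,dx .
\]
If $\varphi\in\mathcal S$ then $\tilde\varphi\in\mathcal S$, since only volumes prime to $p$ occur.

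\subsection{Eisenstein classes}
Let $\HH$ be the space of positive Hermitian forms $h$ of determinant $1$ on $\C^2$, linear in the first variable. The group $\GL_2(\C)$ acts by $gh=|\det g|\,h(g^{-1}\cdot,g^{-1}\cdot)$. We use the coordinates
\[
h(v,v)=\rho^{-1}|v_1-zv_2|^2+\rho|v_2|^2\qquad(z\in\C,\ \rho>0).
\]
The cusps are the lines in $K^2$. The cusp $Ke_1$ is at $\rho=\infty$.

Let $\mathcal P$ be the $R$-module of polynomials $P(\xi,\bar v)$ that are homogeneous of degree $m$ in a row vector $\xi$, and of degree $n$ in the conjugate of a column vector $v$. Put $(gP)(\xi,\bar v)=\det(g)P(\xi g,\overline{g^{-1}v})$. Our coefficient module is the $G_{(p)}$-module $M=\mathrm{Hom}_R(\mathcal P,R)$.

For $v\neq0$ define an $M_\C$-valued $1$-form on $\HH$ by
\[
\omega_v(P)=P(\xi,\bar v)\,(\xi_1d\xi_2-\xi_2d\xi_1),\qquad\text{where }\xi=h(\cdot,v)/h(v,v).
\]
It is closed, being pulled back from a holomorphic form on the affine line $\xi(v)=1$. It satisfies
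\begin{equation}\label{om}
\omega_{\lambda v}=\lambda^{-m-2}\bar\lambda^n\omega_v,\qquad g^*\omega_{gv}(gP)=\omega_v(P).
\end{equation}
The form $\omega_{e_1}(P)=-P((1,-z),e_1)\,dz$ is the usual representative of a boundary class.

Call $\varphi\in\mathcal S_\chi$ \emph{standard} if $\varphi=\bigotimes_\lf\varphi_\lf$, where $\varphi_\lf=\one_{\OO_\lf^2}$ for $\lf\nmid\ff$, and where, for $\lf\mid\ff$, the function $\varphi_\lf(x,y)=a_\lf(x)b_\lf(y)$ is $R$-valued, non-zero modulo $\mm$, and supported on the primitive vectors of $\OO_\lf^2$. For example, one may take $a_\lf=\chi_\lf^{-1}\one_{\OO_\lf^\times}$ and $b_\lf=\one_{\ff\OO_\lf}$.

Let $U=U^p\times\GL_2(\OO_p)$ be any compact open subgroup fixing $\varphi$. The space $Y_U=\GL_2(K)\backslash(\HH\times\GL_2(\A)/U)$ is a finite union of quotients $\Gamma_g\backslash\HH$, where $g\in G^p$ and $\Gamma_g=\GL_2(K)\cap gUg^{-1}\subset G_{(p)}$. For standard $\varphi$, Harder's class $\Eis(\varphi)\in H^1(Y_U,M_\C)$ is represented on the component of $g$ by the value at $s=0$ of
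\begin{equation}\label{eis}
\sum_{Kv\in\mathbf P^1(K)}\chi(t)^{-1}\varphi(v_0)\,\big(\|t\|\,h(v,v)\big)^{-s}\,\omega_v .
\end{equation}
Here $g^{-1}v=tv_0$ with $t\in\A^\times$ and $v_0\in\widehat\OO^2$ primitive. The class attached in \cite{Ha,Be1} to a pair $(\phi_1,\phi_2)$ with $\phi_1/\phi_2=\chi$ differs from such a class by a twist by a character of the determinant. This twist is a unit on each component.

A class in $H^1(\Gamma,M_\C)$ is \emph{integral} if it is represented by a cocycle with values in $M$. A class on $Y_U$ is integral if it is so on each component. This agrees with the definition by sheaf cohomology, since $\GL_2(K)$ has no element of order $p$.

\begin{theorem}\label{A}
Suppose that $\chi\not\equiv1$, and let $\varphi\in\mathcal S_\chi$ be standard. Then
\[
\{a\in\Qb:\ a\,\Eis(\varphi)\text{ is integral}\}=L^\alg(0,\chi)\,R .
\]
The inclusion $\subset$ also holds if $\chi\equiv1$.
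\end{theorem}

\noindent{\it Remark.} If $\chi\equiv1$, then $t\mapsto t^{-m-2}\bar t^{\,n}$ is the trivial character $(\OO/p)^\times\to(R/\mm)^\times$. Since $n\le m\le p-2$, this forces $(m,n)=(p-3,0)$ if $p$ is split, and $(m,n)=(p-2,1)$ if $p$ is inert. So the hypothesis is automatic when $m=n$ or $p>m+3$.

\subsection{The unnormalised series}
For $\varphi\in\mathcal S$ put
\[
E(\varphi,s)=\frac{(m+1)!\,\kappa^n}{\Omega^{m+n+2}}\sum_{0\ne v\in K^2}\varphi(v)\,h(v,v)^{-s}\,\omega_v,\qquad E(\varphi)=E(\varphi,0).
\]
The continuation to $s=0$ is given in \S\ref{S3}. For $\varphi\in\mathcal S_\chi$ put
\[
\varphi_\chi=\frac1w\sum_t\chi(t)\,\varphi(t\,\cdot)\in\mathcal S,\qquad E_\chi(\varphi)=E(\varphi_\chi),
\]
where $t$ runs through representatives of $\A^\times/K^\times\widehat\OO^\times$ that are trivial at $p$. By \eqref{om}, the form $E_\chi(\varphi)$ does not depend on these representatives. The forms $E_\chi(g\varphi)$, for $g\in G^p$, define a class $\mathbf E_\chi(\varphi)$ on $Y_U$.

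The \emph{Whittaker function} of $\varphi\in\mathcal S_\chi$ is the finite sum
\[
W_\varphi(t)=\sum_{z\in\A^\times/\widehat\OO^\times}\chi'(z)\,\tilde\varphi(t/z,z)\qquad(t\in\A^\times).
\]
It lies in $R$ when $t$ is trivial at $p$. Call $\varphi$ \emph{generic} if $W_\varphi(t)\in R^\times$ for some such $t$.

\begin{theorem}\label{B}
Let $\varphi\in\mathcal S_\chi$.
\begin{enumerate}
\item The class $(1-\chi(\lf))\,\mathbf E_\chi(\varphi)$ is integral for all but finitely many primes $\lf$.
\item If $\varphi$ is generic, then $a\,\mathbf E_\chi(\varphi)$ is not integral for any $a\in\Qb\smallsetminus R$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \S\ref{S4}. Part (2) and Theorem \ref{A} are proved in \S\ref{S6}.

\section{Eisenstein series and their behaviour at infinity}\label{S3}

\begin{proposition}\label{cont}
The series $E(\varphi,s)$ extends to an entire function of $s$. The form $E(\varphi)$ is closed, and $g^*E(g\varphi)(gP)=E(\varphi)(P)$ for $g\in G_{(p)}$.
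\end{proposition}

\begin{proof}
Let $Q(v,\bar v)$ be a polynomial on which scalars of modulus one act through a non-trivial character. Then $Qe^{-th}$ and its Fourier transform both vanish at the origin. By Poisson summation,
\[
\Theta(t)=\sum_{v\in K^2}\varphi(v)\,Q(v,\bar v)\,e^{-th(v,v)}
\]
decays exponentially as $t\to\infty$ and as $t\to0$, locally uniformly in $h$ together with its derivatives. Hence
\begin{equation}\label{mel}
\sum_{v\ne0}\varphi(v)\,Q(v,\bar v)\,h(v,v)^{-\sigma}=\frac1{\Gamma(\sigma)}\int_0^\infty\Theta(t)\,t^\sigma\,\frac{dt}t
\end{equation}
is entire in $\sigma$.

Now $h(v,v)^{m+2}\omega_v(P)$ is a form-valued polynomial in $\bar v$, homogeneous of degree $m+n+2$. So $E(\varphi,s)$ is entire. Moreover $dE(\varphi,s)$ is a constant times
\[
s\sum_{v\ne0}\varphi(v)\,h(v,v)^{-s-1}\,d\big(h(v,v)\big)\wedge\omega_v .
\]
This last sum is entire for the same reason, so $dE(\varphi)=0$. The equivariance follows from \eqref{om}.
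\end{proof}

\begin{definition}
A cusp $x$ is \emph{good} for $\varphi$ if
\begin{enumerate}
\item[(a)] $\varphi$ vanishes on the line $x\otimes_K\A$, and
\item[(b)] the integral of $\varphi$ over every translate of this line is zero.
\end{enumerate}
\end{definition}

For a tensor product, each condition holds as soon as it holds for one local factor.

\begin{lemma}\label{decay}
If $Ke_1$ is good for $\varphi$, then $E(\varphi,s)$ decays exponentially as $\rho\to\infty$, locally uniformly in $z$ and $s$.
\end{lemma}

\begin{proof}
Take $Q=h(v,v)^{m+2}\omega_v(P)$ and apply Poisson summation to $\Theta(t)$ in the variable $v_1$. We obtain a sum over $(\alpha,\beta)\in K^2$. Each term is the product of
\[
\tilde\varphi(\alpha,\beta)\exp\big(-\kappa^2\rho|\alpha|^2/t-t\rho|\beta|^2\big),
\]
a number of modulus one, and a polynomial in $\alpha,\bar\beta,z,\bar z,\rho^{\pm1},t^{-1}$. By (a) and (b), the terms with $\alpha\beta=0$ vanish. So $\Theta(t)=O(e^{-\epsilon\rho(t+1/t)})$ for $\rho\ge1$ and some $\epsilon>0$. We conclude by \eqref{mel}.
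\end{proof}

By equivariance the same holds at every good cusp. For good cusps $x,y$ we may therefore put
\[
\bS_\varphi(x,y)=\int_x^yE(\varphi)\in M_\C .
\]
Then
\[
\bS_\varphi(x,y)+\bS_\varphi(y,y')=\bS_\varphi(x,y'),\qquad \bS_{g\varphi}(gx,gy)=g\,\bS_\varphi(x,y)\quad(g\in G_{(p)}).
\]
If $\Gamma\subset G_{(p)}$ fixes $\varphi$ and $x$ is good, the cocycle $\gamma\mapsto\bS_\varphi(x,\gamma x)$ represents the class of $E(\varphi)$ in $H^1(\Gamma,M_\C)$.

\section{Evaluation on modular symbols}\label{S4}

\subsection{Elliptic functions at torsion points}\label{ell}
We write $\sum^*$ for a sum over non-zero elements of $K$, regularised as follows. Insert the absolute value of each summation variable to the power $-2s$, and evaluate the continuation at $s=0$.

Identify $K/\OO$ with the torsion of $\mathcal E$ by $x\mapsto\Omega x$, and let $\wp$ be the Weierstrass function of $\Omega\OO$. For $0\ne x\in K/\OO$ and $k\ne2$, put
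\[
F_k(x)=(k-1)!\,\Omega^{-k}\rsum_{\beta\in x+\OO}\beta^{-k},
\]
and put $F_2=\wp$. We use the following classical facts \cite{We}.
\begin{itemize}
\item For $k\ge3$ one has $F_k=(-1)^k\wp^{(k-2)}$.
\item For $k=2$ the displayed series differs from $\wp$ by a constant.
\item $F_1$ is odd and differs from the Weierstrass zeta function by a real-linear function.
\end{itemize}
By the addition formulas, if $x$, $x'$ and $x+x'$ are non-zero, then
\begin{equation}\label{add}
F_1(x+x')-F_1(x)-F_1(x')=\ell(x,x'),\qquad \ell(x,x')^2=\wp(x)+\wp(x')+\wp(x+x').
\end{equation}
Here $2\ell(x,x')$ is the slope of the chord or tangent through $x$ and $x'$. For $x$ of order $N$ this gives
\begin{equation}\label{F1}
NF_1(x)=-\sum_{j=1}^{N-2}\ell(jx,x).
\end{equation}
Non-zero torsion points of order prime to $p$ have coordinates in $R$. So $F_k(x)\in R$ at such points, for every $k\ge1$.

Call a Schwartz function $\phi$ on $\A$ \emph{balanced} if $\phi(0)=\hat\phi(0)=0$. If $\phi$ is balanced and periodic modulo $c\widehat\OO$, with $c\in K^\times$, then
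\begin{equation}\label{Gk}
(k-1)!\,\Omega^{-k}\rsum_\beta\phi(\beta)\beta^{-k}=c^{-k}\sum_{b\in K/c\OO}\phi(b)F_k(b/c).
\end{equation}
Indeed $b=0$ does not contribute, and for $k=2$ the constant cancels.

\subsection{One period}
Let $P_0=\xi_2^m\bar v_1^n$, and for $\varphi\in\mathcal S$ put
\[
I(\varphi)=\frac{m!\,n!}{\Omega^{m+n+2}}\rsum_{\alpha,\beta}\tilde\varphi(\alpha,\beta)\,\bar\alpha^{-n-1}\beta^{-m-1}.
\]

\begin{proposition}\label{period}
If $Ke_1$ and $Ke_2$ are good for $\varphi$, then
\[
\bS_\varphi(Ke_2,Ke_1)(P_0)=I(\varphi),
\]
and this number lies in $R$.
\end{proposition}

\begin{proof}
We integrate along the geodesic $z=0$. By Lemma \ref{decay} the integral of $E(\varphi,s)$ is entire in $s$. For $\mathrm{Re}\,s$ large we compute it term by term. By (a), only vectors with $v_1v_2\ne0$ occur.

Put $u=\rho|v_2|^2/h(v,v)$, which runs from $0$ to $1$. Then
\[
\xi=\Big(\frac{1-u}{v_1},\frac u{v_2}\Big),\qquad h(v,v)^2=\frac{|v_1v_2|^2}{u(1-u)} .
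\]
Hence
\[
\int h(v,v)^{-s}\omega_v(P_0)=\frac{\bar v_1^n}{v_1v_2^{m+1}}\,|v_1v_2|^{-s}\int_0^1u^{m+s/2}(1-u)^{s/2}\,du .
\]
The period is therefore
\[
\frac{m!\,\kappa^n}{\Omega^{m+n+2}}\rsum_{v_1,v_2}\varphi(v_1,v_2)\,\bar v_1^nv_1^{-1}v_2^{-m-1}.
\]
For a Schwartz function $\phi$ on $\A$, Poisson summation gives
\[
\sum_{\alpha\in K}\phi(\alpha)\bar\alpha^{n+1}e^{-\kappa t|\alpha|^2}=t^{-n-2}\sum_{\alpha\in K}\hat\phi(\alpha)\alpha^{n+1}e^{-\kappa|\alpha|^2/t}.
\]
Integrating against $dt$, we get
\[
\kappa^n\rsum\phi(\alpha)\,\bar\alpha^n\alpha^{-1}=n!\rsum\hat\phi(\alpha)\,\bar\alpha^{-n-1}.
\]
Applied in the variable $v_1$, this shows that the period is $I(\varphi)$.

The conditions at the two cusps say that $\tilde\varphi$ is balanced in each variable. Choose an integer $N$ prime to $p$ such that $\tilde\varphi$ is supported on $N^{-1}\widehat\OO^2$ and periodic modulo $N\widehat\OO^2$. By \eqref{Gk},
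\[
I(\varphi)=N^{-m-n-2}\sum_{a,b\in N^{-1}\OO/N\OO}\tilde\varphi(a,b)\,F_{n+1}(\bar a/N)\,F_{m+1}(b/N)\in R.\qedhere
\]
\end{proof}

\subsection{All periods}
For an ideal $\NN$, let $\Gamma(\NN)\subset\SL_2(\OO)$ be the principal congruence subgroup.

\begin{proposition}\label{all}
If $x$ and $x'$ are good for $\varphi\in\mathcal S$, then $\bS_\varphi(x,x')\in M$.
\end{proposition}

\begin{proof}
For a cusp $y$, choose a generator $\mathbf y$ of $y\cap(\OO\otimes\Z_{(p)})^2$, and put
\[
P_y=\xi(\mathbf y)^m\,\overline{\det(v,\mathbf y)}^{\,n}.
\]
Call two cusps \emph{transverse} if they are distinct modulo each prime above $p$.

Let $y$ be good and transverse to $x$. There is $g\in G_{(p)}$ with $ge_1\in x$ and $ge_2\in y$, and $gP_0$ is a unit multiple of $P_y$. Proposition \ref{period}, applied to $g^{-1}\varphi$, gives $\bS_\varphi(y,x)(P_y)\in R$. If $y$ is also transverse to $x'$, it follows that
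\[
\bS_\varphi(x,x')(P_y)=\bS_\varphi(y,x')(P_y)-\bS_\varphi(y,x)(P_y)\in R .
\]
It remains to show that these $P_y$ span $\mathcal P$.

After acting by $G_{(p)}$, we may assume that, modulo each prime above $p$, both $x$ and $x'$ are coordinate axes. The good cusps are permuted by $\Gamma(\NN)$ for some $\NN$ prime to $p$, and this group surjects onto $\SL_2(\OO/p)$. So for every $t\in(\OO/p)^\times$ there is a good cusp $y$ with $\mathbf y\equiv(1,t)\pmod p$. It is transverse to $x$ and $x'$, and
\[
P_y\equiv(\xi_1+t\xi_2)^m(\bar t\,\bar v_1-\bar v_2)^n\pmod\mm .
\]
The coefficients of this polynomial are unit multiples of the $t^i\bar t^{\,j}$, with $0\le i\le m$ and $0\le j\le n$. Since $p\nmid D$ and $m,n\le p-2$, these are pairwise distinct characters of $(\OO/p)^\times$. They are therefore linearly independent, and the $P_y$ span $\mathcal P/\mm\mathcal P$. We conclude by Nakayama's lemma.
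\end{proof}

\subsection{Proof of Theorem \ref{B}(1)}
Replacing $\varphi$ by $g\varphi$, it suffices to treat the component of $\Gamma=\Gamma_1$.

The character $t\mapsto t^{-m}\bar t^{\,n+2}$ of $(\OO/p)^\times$ is non-trivial. Its triviality would force $(m,n)=(0,p-3)$ for split $p$, or $(m,n)=(1,p-2)$ for inert $p$. Both contradict $m\ge n$ and $p\ge5$. So there are infinitely many primes $\cc$ with $\chi(\cc)^{-1}\not\equiv(N\cc)^2\pmod\mm$.

Choose such a prime $\cc$, and a prime $\lf\ne\cc$. We require that both are prime to $p\ff$, that $\varphi$ is spherical at both, and that $U$ has $\GL_2(\OO_\lf)\times\GL_2(\OO_\cc)$ as a direct factor. Define $\varphi'\in\mathcal S_\chi$ by replacing the components of $\varphi$ at $\lf$ and $\cc$ with
\[
\varphi'_\lf=\one_{\OO_\lf^2}-\one_{\OO_\lf\oplus\lf\OO_\lf},\qquad
\varphi'_\cc=\one_{\cc^{-1}\OO_\cc\oplus\OO_\cc}-N\cc\cdot\one_{\OO_\cc^2}.
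\]
At the cusp $Ke_1$, the first satisfies (a) and the second satisfies (b). So $Ke_1$ is good for $\varphi'_\chi$. This function is fixed by the stabiliser $\Gamma'\subset\Gamma$ of the line $\langle e_1\rangle$ modulo $\lf\cc$. By Proposition \ref{all}, the class of $E_\chi(\varphi')$ in $H^1(\Gamma',M_\C)$ is integral.

Its corestriction to $\Gamma$ is then integral too. It is the class of $E_\chi(\sum_{\gamma\in\Gamma/\Gamma'}\gamma\varphi')$. By strong approximation, $\Gamma/\Gamma'=\mathbf P^1(\OO/\lf)\times\mathbf P^1(\OO/\cc)$. Summing over lines, the components of $\sum\gamma\varphi'$ at $\lf$ and $\cc$ are
\[
N\lf\cdot(\one_{\OO_\lf^2}-\one_{\lf\OO_\lf^2})\qquad\text{and}\qquad\one_{\cc^{-1}\OO_\cc^2}-(N\cc)^2\,\one_{\OO_\cc^2}.
\]
A scalar id\`ele $t$, trivial at $p$, acts on $E_\chi$ through $\chi(t)$. So the corestriction is the class of
\[
N\lf\cdot(1-\chi(\lf))\big(\chi(\cc)^{-1}-(N\cc)^2\big)\,E_\chi(\varphi).
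\]
The factors other than $1-\chi(\lf)$ are units. \qed

\section{Non-vanishing modulo $\mm$ of twisted $L$-values}\label{S5}

Let $q\nmid6ph_K$ be a prime that splits in $K$ into principal primes, and let $\qq=(\varpi)$ be one of them. Then $\OO_\qq=\Z_q$. The group $\A^\times/K^\times\prod_{\lf\ne\qq}\OO_\lf^\times$ is an extension of the class group by $\Z_q^\times/\OO^\times$. It is therefore the product of $1+q\Z_q$ and a finite group of order prime to $q$. Let
\[
\langle\cdot\rangle:\A^\times\to1+q\Z_q
\]
be the projection. Let $X_\qq$ be the set of non-trivial finite order characters of $1+q\Z_q$, viewed as Hecke characters through $\langle\cdot\rangle$. ``Almost all'' will mean all but finitely many.

Suppose that the id\`ele $t$ is trivial at $\qq$, and that $(\alpha)$ is the $h_K$-th power of its ideal. Then
\begin{equation}\label{brk}
\alpha\,\langle t\rangle^{h_K}\ \text{ is a root of unity in }\Z_q .
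\end{equation}
In particular $\langle\lf\rangle\ne1$ for every prime $\lf\ne\qq$. Roots of unity of $q$-power order are distinct modulo $\mm$. Hence, for $c\in R$,
\begin{equation}\label{euler}
1-c\,\theta(\lf)^{\pm1}\in R^\times\quad\text{for almost all }\theta\in X_\qq .
\end{equation}

\begin{proposition}\label{nv}
Let $1\le k\le p$, and let $\nu$ be a Hecke character of type $(k,0)$, unramified above $pq$. Then
\[
\mathcal L(\theta)=(k-1)!\,\Omega^{-k}L(0,\nu\theta)
\]
lies in $R^\times$ for almost all $\theta\in X_\qq$.
\end{proposition}

\subsection{An independence lemma}
Reduction identifies $T=K_\qq/\OO_\qq$ with the $\qq$-power torsion of $\Eb$.

\begin{lemma}\label{indep}
Let $\beta_1,\dots,\beta_d\in\Z_q^\times$ satisfy $\beta_i/\beta_j\notin K$ for $i\ne j$. Let $f_1,\dots,f_d$ be rational functions on $\Eb$. Suppose that for infinitely many $r$ the sum $\sum_jf_j(\beta_jy)$ is defined and vanishes on some coset $Y_r$ of $T[q^r]$ in $T$. Then $f_1$ is constant.
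\end{lemma}

\begin{proof}
Put $\iota(y)=(\beta_jy)_j\in\Eb^d$, and let $A$ be the Zariski closure of $\iota(T)$. Since $T$ is a divisible $\OO$-module, $A$ is an $\OO$-stable abelian subvariety. Each projection $\pr_j:A\to\Eb$ is surjective.

Let $Z_r$ be the closure of $\bigcup_{r'\ge r}\iota(Y_{r'})$. These closed sets are non-empty and decrease, so they stabilise. Each $Z_r$ is stable under translation by $\iota(T[q^r])$. Their limit is thus stable under $A$, and equals $A$. Hence $\sum_jf_j\circ\pr_j=0$ on $A$.

Suppose that $f_1$ has a pole. The polar components of $f_j\circ\pr_j$ are cosets of the identity component $A_j$ of $\ker\pr_j$. A polar component of $f_1\circ\pr_1$ must be cancelled, so $A_1=A_j$ for some $j\ne1$. The image of $A$ under $(\pr_1,\pr_j)$ is then an elliptic curve. So there are an integer $c\ne0$ and $\epsilon\in\mathrm{End}(\Eb)$ with $\epsilon\circ\pr_1=c\cdot\pr_j$.

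The projections commute with $\OO$, and therefore so does $\epsilon$. The algebra $\mathrm{End}(\Eb)\otimes\Q$ is either $K$ or a quaternion algebra, and in both cases $K$ is its own centraliser. So $\epsilon\in\OO$. Evaluating on $\iota(T)$ gives $\epsilon\beta_1=c\beta_j$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{nv}}

\noindent{\it Step 1: a finite sum.} Let $\phi$ be the function on the ad\`eles away from $\qq$ whose component at $\lf$ is $\nu_\lf^{-1}\one_{\OO_\lf^\times}$ if $\nu$ is ramified at $\lf$, and $\one_{\OO_\lf}$ otherwise. Choose id\`eles $t_1=1,\dots,t_{h_K}$ that represent the class group and are trivial above $pq$. Put $\phi_i=\nu(t_i)\phi(t_i\,\cdot)$. Choose an integer $N$ prime to $pq$ such that each $\phi_i$ is supported on $N^{-1}\widehat\OO$ and periodic modulo $N\widehat\OO$.

Let $\theta$ have order $q^{r-1}$, hence conductor $\qq^r$. Sorting ideals by their class gives
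\[
w\,L(0,\nu\theta)=\sum_i\theta(t_i)\rsum_\lambda\big(\phi_i\otimes\theta_\qq^{-1}\one_{\Z_q^\times}\big)(\lambda)\,\lambda^{-k}.
\]
The functions in parentheses are balanced, so we may apply \eqref{Gk} with $c=N\varpi^r$. For $b\in N^{-1}\OO/N\OO$ put $x_b=b/N\in\mathcal E[N^2]$. For $0\ne y\in T$ put
\[
g_i(y)=\sum_b\phi_i(b)\,F_k(\varpi^{-r}x_b+y),
\]
where $\varpi^{-r}$ acts as an automorphism of $\mathcal E[N^2]$. The functions $g_i$ depend on $r$ only through the class of $\varpi^r$ modulo $N^2$. With $y_r=1/(N\varpi^r)\in T$, the Chinese remainder theorem gives
\[
w\,(N\varpi^r)^k\mathcal L(\theta)=\sum_i\ \sum_{a\in(\Z/q^r)^\times}\theta(\langle t_i\rangle a^{-1})\,g_i(ay_r).
\]
In particular $\mathcal L(\theta)\in R$.

For $u\in\OO^\times$ we have $F_k(ux)=u^{-k}F_k(x)$ and $\phi_i(ub)=u^k\phi_i(b)$. Hence $g_i(uy)=g_i(y)$. Put
\[
H(y)=\sum_i\ \sum_{\eta\in\mu_{q-1}/\OO^\times}g_i(\eta\langle t_i\rangle y).
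\]
This function is invariant under $\mu_{q-1}$. Writing $a=\eta\langle t_i\rangle a'$ we obtain
\begin{equation}\label{LH}
(N\varpi^r)^k\mathcal L(\theta)=\sum_{a'\in(1+q\Z_q)/(1+q^r\Z_q)}\theta(a')^{-1}H(a'y_r).
\end{equation}

Fix representatives $\eta$, including $\eta=1$. The multipliers $\eta\langle t_i\rangle$ are pairwise non-proportional over $K$. Indeed, suppose that $\eta\langle t_i\rangle=\lambda\eta'\langle t_j\rangle$ with $\lambda\in K^\times$. By \eqref{brk}, the ideal of $t_i/t_j$ is $(\lambda^{-1})$. So $i=j$, and $\lambda=\eta/\eta'$ is a unit of $\OO$.

\smallskip
\noindent{\it Step 2: Frobenius.} From now on we work modulo $\mm$. Choose a finite field $\mathbf F_Q$ that contains $\mu_q$ and the values of the $\phi_i$. We also require that $\Eb$, the action of $\OO$, and the points of $\Eb[N^2\qq]$ are defined over it.

Frobenius acts on $T$ by some $\tau\in1+q\Z_q$. It commutes with $F_k$; for $k=1$ this follows from \eqref{F1}. So $H(y)^Q=H(\tau y)$. Let $q^e$ be the exact power of $q$ dividing $Q-1$, and fix a generator $y_0$ of $T[q^e]$.

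Suppose that $\mathcal L(\theta)\equiv0$ and $r\ge2e$. By \eqref{LH} and a change of variable,
\[
\sum_a\theta(a)^{-1}H(ay)=0
\]
for every generator $y$ of $T[q^r]$. Raising to the power $Q^j$ gives the same identity with $\theta^{Q^j}$ in place of $\theta$.

The powers of $Q$ are dense in $1+q^e\Z_q$. So the $\theta^{Q^j}$ run through the products of $\theta$ with all characters trivial on $1+q^{r-e}\Z_q$. Summing over these characters restricts the sum to $a=1+q^{r-e}c$, with $c\in\Z/q^e$. For such $a$ we have $\theta(a)^{-1}=\zeta^c$, where $\zeta$ is a primitive $q^e$-th root of unity. Therefore
\begin{equation}\label{short}
\sum_{c\in\Z/q^e}\zeta^cH(y+cy_0)=0\qquad\text{whenever }q^{r-e}y=y_0 .
\end{equation}

\smallskip
\noindent{\it Step 3: poles.} Suppose that $\mathcal L(\theta)\equiv0$ for infinitely many $\theta$. Then \eqref{short} holds for infinitely many $r$, with the same $\zeta$ and the same functions $g_i$. Its left side is $\sum_\beta f_\beta(\beta y)$, where $\beta=\eta\langle t_i\rangle$ and
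\[
f_\beta(x)=\sum_c\zeta^c\,g_i(x+c\beta y_0).
\]
Each $f_\beta$ has the form $\sum_jc_jF_k(x+x_j)$, where the $x_j$ are distinct torsion points of order prime to $p$ and $\sum_jc_j=0$. We claim that it is given by a rational function on $\Eb$, with a pole at $-x_j$ whenever $c_j\ne0$ and $x_j\ne0$.

For $k\ge2$, the function $F_k$ is a polynomial in $\wp$ and $\wp'$. Its only pole is at the origin, with leading coefficient $(k-1)!\not\equiv0$. For $k=1$, formula \eqref{add} rewrites $f_\beta$ as a constant plus $\sum_{x_j\ne0}c_j\ell(x,x_j)$, and shows that the poles of $\ell(\cdot,x_j)$ are exactly $0$ and $-x_j$. This proves the claim.

Since $\phi_1$ is non-zero modulo $\mm$, the function $f_1$ has a pole. This contradicts Lemma \ref{indep}. \qed

\section{Proof of the main theorems}\label{S6}

\subsection{Periods and the Whittaker function}
Let $\varphi\in\mathcal S_\chi$. The partial Fourier transform of $\varphi(z\,\cdot)$ is $\|z\|^{-1}\tilde\varphi(\alpha/z,z\beta)$. Moreover, for $\alpha,\beta\in K^\times$,
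\[
\bar\alpha^{-n-1}\beta^{-m-1}=\overline{\alpha\beta}^{\,-n-1}\chi'(\beta).
\]
Grouping the terms of $I(\varphi_\chi)$ according to $\lambda=\alpha\beta$ therefore gives
\begin{equation}\label{IW}
I(\varphi_\chi)=\frac{m!\,n!}{\Omega^{m+n+2}}\rsum_\lambda W_\varphi(\lambda)\,\bar\lambda^{-n-1}.
\end{equation}

Put $\mathbf n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $\mathbf d(t)\varphi=\|t\|^{-1}\left(\begin{smallmatrix}t&0\\0&1\end{smallmatrix}\right)\varphi$. A change of variable shows that
\begin{equation}\label{Wact}
W_{\mathbf n(u)\varphi}(t)=\psi(-ut)W_\varphi(t),\qquad W_{\mathbf d(t')\varphi}(t)=W_\varphi(t't).
\end{equation}

The function $W_\varphi$ factors when $\varphi$ does. At a prime $\lf$ where $\chi$ is unramified, consider a local factor $a\otimes b$ with $a$ and $b$ invariant under $\OO_\lf^\times$. For an unramified character $\nu$ we have
\begin{equation}\label{local}
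\sum_{t\in K_\lf^\times/\OO_\lf^\times}\nu(t)W_\lf(t)=Z(\hat a,\nu)\,Z(b,\nu\chi'),\qquad Z(b,\nu)=\sum_{t\in K_\lf^\times/\OO_\lf^\times}b(t)\nu(t).
\end{equation}
For the spherical function this is the product of the Euler factors of $\nu$ and $\nu\chi'$.

\subsection{Proof of Theorem \ref{B}(2)}
Let $\varphi$ be generic, and suppose that $a\,\mathbf E_\chi(\varphi)$ is integral with $a\notin R$. Then $a^{-1}\in\mm$. So for every $g\in G^p$, the class of $E_\chi(g\varphi)$ on $\Gamma_g$ is represented by a cocycle with values in $\mm M$. We construct a combination of periods and compute it modulo $\mm$ in two ways.

\smallskip
\noindent{\it Step 1: the test function.} Choose a Hecke character $\mu$ of type $(0,n+1)$, unramified at $p$. Then $\mu\chi'$ has type $(m+1,0)$. Let $S$ be a finite set of primes, not above $p$, outside which $\chi$ and $\mu$ are unramified, $\varphi$ is spherical and $U$ is maximal.

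By genericity, the $S$-factor $W_S$ of $W_\varphi$ is a unit at some $t_0\in K_S^\times$. Choose a principal congruence subgroup $U_1\subset\OO_S^\times$, of non-trivial level at each prime of $S$, such that $\mu$ is trivial on $U_1$ and $W_S$ is constant on $t_0U_1$.

The set $t_0U_1$ is an additive coset, and $W_S$ has bounded support. On this support, $\one_{t_0U_1}$ is an $R$-linear combination of characters $t\mapsto\psi(-ut)$ with $u\in K_S$. By \eqref{Wact}, some $R$-linear combination $\varphi'_S$ of the $\mathbf n(u)\varphi_S$ has Whittaker function $\one_{t_0U_1}$.

Choose two distinct primes $\cc_1,\cc_2\notin S$, not above $p$, and put
\[
a_1=\one_{\OO_{\cc_1}}-\one_{\cc_1\OO_{\cc_1}},\qquad a_2=\one_{\OO_{\cc_2}}-N\cc_2\cdot\one_{\cc_2\OO_{\cc_2}}.
\]
Let $\varphi'$ have component $\varphi'_S$ at $S$, have component $a_i\otimes a_i$ at $\cc_i$, and be spherical elsewhere. It is an $R$-linear combination of translates of $\varphi$. The component at $\cc_1$ satisfies (a), and the component at $\cc_2$ satisfies (b), at both $Ke_1$ and $Ke_2$.

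Finally, choose $\qq=(\varpi)$ as in \S\ref{S5}, with $q$ prime to $S$, $\cc_1$ and $\cc_2$. Any large prime $q$ that splits completely in the Hilbert class field will do. For $\theta\in X_\qq$ of conductor $\qq^r$, put
\[
\varphi^\theta=\sum_{a\in(\OO/\qq^r)^\times}\theta_\qq(a)\,\mathbf n_\qq(a\varpi^{-r})\,\varphi',
\]
where $\mathbf n_\qq$ acts at $\qq$ only. By \eqref{Wact}, its Whittaker function at $\qq$ is $G(\theta)\theta_\qq^{-1}\one_{\OO_\qq^\times}$. Here $G(\theta)$ is a Gauss sum, and is a unit because $q\ne p$.

Let $U'=U_1\times\prod_{\lf\notin S}\OO_\lf^\times$. Choose representatives $t$ of $\A^\times/K^\times U'$ that are trivial at $p$ and at $\qq$, and put
\[
B(\theta)=\sum_t\mu\theta(t)\,I\big((\mathbf d(t)\varphi^\theta)_\chi\big).
\]

\smallskip
\noindent{\it Step 2: $B(\theta)$ is a unit for almost all $\theta$.} The function $\mu\theta\cdot W_{\varphi^\theta}$ is invariant under $U'$. By \eqref{IW} and \eqref{Wact}, $B(\theta)$ is the value at $s=0$ of
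\[
\#(K^\times\cap U')\,\frac{m!\,n!}{\Omega^{m+n+2}}\sum_{t\in\A^\times/U'}\mu\theta(t)\,\|t\|^s\,W_{\varphi^\theta}(t).
\]
By \eqref{local},
\[
B(\theta)=\#(K^\times\cap U')\,G(\theta)\,\mu\theta(t_0)\,e(\theta)\cdot\frac{n!\,L(0,\mu\theta)}{\Omega^{n+1}}\cdot\frac{m!\,L(0,\mu\chi'\theta)}{\Omega^{m+1}} .
\]
The term $e(\theta)$ accounts for the missing Euler factors at $S$ and the modified ones at $\cc_1$ and $\cc_2$. It is a product of a fixed finite set of factors $1-c\,\theta(\lf)^{\pm1}$ with $c\in R^\times$. By \eqref{euler} it is a unit for almost all $\theta$.

Proposition \ref{nv} applies to the last $L$-value. For the first one, compose $\mu\theta$ with complex conjugation. This does not change the $L$-function, and gives a character of type $(n+1,0)$ twisted by an element of $X_{\bar\qq}$. So Proposition \ref{nv} applies again, with $\bar\qq$ in place of $\qq$. Hence $B(\theta)\in R^\times$ for almost all $\theta$.

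\smallskip
\noindent{\it Step 3: $B(\theta)\in\mm$ for every $\theta$.} Fix one of the representatives $t$, and put $\varphi''=(\mathbf d(t)\varphi')_\chi$, using class group representatives trivial at $\qq$. Since $\sum_a\theta_\qq(a)=0$, it suffices to prove that
\begin{equation}\label{goal}
I\big(\mathbf n_\qq(a\varpi^{-r})\varphi''\big)\bmod\mm\quad\text{does not depend on }a\in(\OO/\qq^r)^\times .
\end{equation}
The cusps $Ke_1$ and $Ke_2$ are good for $\varphi''$ and for all the $\mathbf n_\qq(u)\varphi''$, thanks to the components at $\cc_1$ and $\cc_2$. Write $\bS=\bS_{\varphi''}$. It takes values in $M$ by Proposition \ref{all}.

The function $\mathbf d(t)\varphi'$ is an $R$-linear combination of translates $g\varphi$, with $g\in G^p$ trivial at $\qq$. So there is an ideal $\NN$, prime to $p\qq$, with two properties. The principal congruence subgroup of $\GL_2(\widehat\OO)$ of level $\NN$ fixes $\varphi''$. And the class of $E(\varphi'')$ on $\Gamma(\NN)$ is represented by a cocycle $c$ with values in $\mm M$. Thus
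\[
\bS(Ke_1,\gamma Ke_1)=c(\gamma)+(\gamma-1)b\qquad(\gamma\in\Gamma(\NN))
\]
for some $b\in M_\C$. These are linear equations over $\Qb$, so we may take $b\in M_{\Qb}$. Choose $j\ge1$ with $p^jb\in\mm M$. For every good cusp $y$ and every $\gamma\in\Gamma(p^j\NN)$ we get
\begin{equation}\label{orbit}
\bS(y,\gamma y)=c(\gamma)+(\gamma-1)\big(b+\bS(Ke_1,y)\big)\in\mm M .
\end{equation}

Represent each class $a$ by an element of $p^j\NN$, and put $u=a\varpi^{-r}\in K$. Then $\mathbf n_\qq(u)\varphi''=\mathbf n(u)\varphi''$, where $\mathbf n(u)\in G_{(p)}$ is congruent to $1$ modulo $p$. By Proposition \ref{period} and equivariance,
\[
I(\mathbf n(u)\varphi'')=\bS(y_a,Ke_1)(\mathbf n(-u)P_0)\equiv\bS(y_a,Ke_1)(P_0)\pmod\mm ,
\]
where $y_a$ is the line spanned by $(-a,\varpi^r)$.

The vectors $(-a,\varpi^r)\in\OO^2$ are unimodular, and congruent to each other modulo $p^j\NN$. They are therefore equivalent under $\Gamma(p^j\NN)$. To see this, move one of them to $e_1$ by $\SL_2(\OO)$, take the other as the first column of a matrix in $\SL_2(\OO)$, and clear the upper right entry modulo $p^j\NN$ by a column operation. Now \eqref{orbit} gives \eqref{goal}.

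Steps 2 and 3 contradict each other. \qed

\subsection{Proof of Theorem \ref{A}}
Let $\varphi$ be standard. For $\mathrm{Re}\,s$ large, group the vectors in
\[
\frac1w\sum_t\chi(t)\,\|t\|^s\,E\big((g\varphi)(t\,\cdot),s\big)
\]
according to the line they span. If $g^{-1}v=tv_0$ with $v_0$ primitive, then
\[
\sum_{z\in\A^\times/\widehat\OO^\times}\chi(z)\|z\|^s\varphi(zg^{-1}v)=L(s,\chi)\,\chi(t)^{-1}\|t\|^{-s}\varphi(v_0).
\]
Comparing with \eqref{eis} and setting $s=0$ gives
\begin{equation}\label{final}
\mathbf E_\chi(\varphi)=L^\alg(0,\chi)\,\Eis(\varphi).
\end{equation}

Next, $\varphi$ is generic. At $\lf\nmid\ff$ we have $W_\lf(1)=1$. At $\lf\mid\ff$, the functions $\hat a_\lf$ and $b_\lf$ are locally constant and non-zero modulo $\mm$. Choose $\alpha,\beta\in K_\lf^\times$ of least valuation such that $\hat a_\lf(\alpha)$ and $b_\lf(\beta)$ are units. In the sum defining $W_\lf(\alpha\beta)$, the term $z=\beta$ is a unit and all other terms lie in $\mm$. So $W_\lf(\alpha\beta)$ is a unit.

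Theorem \ref{B}(2) and \eqref{final} now give the inclusion $\subset$. If $\chi\not\equiv1$, then $\chi$ modulo $\mm$ is a non-trivial ray class character, so $1-\chi(\lf)$ is a unit for infinitely many $\lf$. Theorem \ref{B}(1) and \eqref{final} give the opposite inclusion. \qed

\end{document}
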